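# The spectral norm, symmetric cubes and $C^0$-symplectic structures on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the four-sphere, and more generally each sphere $S^{4k}$, has no atlas whose transition maps are locally uniform limits of symplectic embeddings. This answers Hofer's question on $C^0$-symplectic structures for these spheres. We first establish a local $C^0$-estimate for the spectral norm in the sheaf model of filtered Floer theory, and use it to quantize symplectic homeomorphisms of balls. We then glue the quantizations over a $C^0$-symplectic manifold $X$ and study a $\mathbb Z/3$-equivariant product on the twisted sectors of $X^3$. Its structure constant replaces the total Chern class modulo 3, and no such class exists on $S^{4k}$.

**Contents**

§1. Introduction and the main results
§2. The action filtration and the spectral norm
§3. Quantization of symplectic homeomorphisms
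  3.1. The local estimate
  3.2. Passage to the limit
§4. Gluing over a $C^0$-symplectic manifold
§5. Twisted sectors in a Darboux chart
§6. The global product
  6.1. Definition of the algebra
  6.2. Relation with the Euler classes
§7. Proofs of the main theorems
§8. Remarks on the remaining spheres

## §1. Introduction and the main results

By the Eliashberg–Gromov theorem, a diffeomorphism which is a uniform limit of symplectic maps is symplectic. This suggests the following notion (see [OM], [BO]).

**Definition 1.1.** A homeomorphism between open subsets of $\mathbb R^{2n}$ is *symplectic* if each point of its domain has a neighborhood on which it is a uniform limit of smooth symplectic embeddings. A *$C^0$-symplectic structure* on a topological manifold is an atlas whose transition maps are symplectic homeomorphisms.

A basic question, usually attributed to Hofer, asks whether $S^4$, or any sphere of dimension greater than two, carries such a structure. Neither of the two smooth obstructions applies directly. There is no two-form to which Stokes' theorem could be applied, and there is no tangent bundle on which to put an almost complex structure. One can approximate each transition map locally by smooth symplectic maps, but the approximations do not satisfy the cocycle condition.

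Symplectic homeomorphisms are known to be rigid in some respects [HLS] and flexible in others [BO], [BHS1]. Cristofaro-Gardiner and Zhang [CZ] showed that a $C^0$-symplectic structure determines a bi-Lipschitz structure and deduced non-existence results. That obstruction vanishes on smoothable manifolds, for which we know of no earlier obstruction other than orientability.

**Theorem I.** *For every $k\ge1$, the sphere $S^{4k}$ admits no $C^0$-symplectic structure. In particular $S^4$ admits none.*

This follows from a general constraint. Put $\mathbb F=\mathbb F_3$, and let $G=\langle\sigma\rangle\subset S_3$ be the subgroup of order three. For the trivial action on $X$ we have $H^*_G(X)=H^*(X)\otimes H^*(BG)$. Let $u$ generate $H^2(BG)$. Conjugation by a transposition induces an involution $f\mapsto\bar f$ of $H_G^*(X)$, with $\bar u=-u$.

For a closed oriented topological $2n$-manifold $X$, let
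$$e(X)\in H^{2n}(X),\qquad e_G(X)\in H^{4n}_G(X)$$
be the restrictions to the diagonal of the Thom class of the diagonal in $X^2$ and of the $G$-equivariant Thom class of the diagonal in $X^3$.

**Theorem II.** *Let $X$ be a closed connected topological $2n$-manifold with $H_i(X;\mathbb Z)=0$ for $i=1,2,3$. If $X$ has a $C^0$-symplectic structure, then there is a class $f\in H^{2n}_G(X)$ such that*

1. *$f\bar f=\pm e_G(X)$;*
2. *the image of $f$ in $H^{2n}(X)$ is $\pm e(X)$.*

On an almost complex manifold the class $u^n+c_1u^{n-1}+\dots+c_n$ has these properties. Thus Theorem II recovers part of the obstruction to almost complex structures on spheres found by Borel and Serre [BS].

One of our tools is analogous to the spectral norm of Oh's mini-max theory [Oh]. There the spectral invariant $\rho(H;a)$ is the least action level at which a class can be represented. Levels are subadditive under the pants product and vary continuously in the uniform norm of $H$, so they extend to non-smooth data. The resulting norm
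$$\gamma(\widetilde\phi)=\rho(\widetilde\phi;1)+\rho(\widetilde\phi^{-1};1) \tag{1.1}$$
is the total level of two mutually inverse classes.

We apply an interleaving distance to the transition maps of an atlas. As no almost complex structure is available on $X$, we use Tamarkin's sheaf model [Ta1] of the action filtration. It assigns a category $\mathcal T(U)$ to each open set $U\subset\mathbb R^{2n}$. In §2 we recall this model and define the analogue of (1.1). In §3 we prove the following.

**Theorem III.** *Let $B\subset\mathbb R^{2n}$ be a ball. Let $\psi:11\overline B\to\mathbb R^{2n}$ be a topological embedding which is the uniform limit of compactly supported Hamiltonian diffeomorphisms $\Psi_j$. Then the functors induced by the $\Psi_j$ converge in the spectral norm to a fully faithful functor $\mathcal T(B)\to\mathcal T(\mathbb R^{2n})$. Up to shifts of action and degree, this functor depends only on $\psi$.*

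Asano and Ike [AI2] quantized globally defined Hamiltonian homeomorphisms by such a limit; see also [GV]. In Theorem III nothing is assumed about the $\Psi_j$ outside a ball. We overcome this with a local exchange of two factors, a device adapted from Buhovsky, Humilière and Seyfaddini [BHS2].

In §4 we glue these functors over $X$. For smooth manifolds, microlocal categories were glued in [Ta2] and [NS]. In §§5–6 we multiply natural transformations from the identity to the permutations of the third tensor power. The resulting algebra is modelled on the orbifold cohomology of a symmetric product [CR], [FG], [LS]. In that theory, the square of the generator of the sector of $\sigma$ is governed by the elliptic curve with an automorphism of order three. This explains the prime 3, although no curves appear in our proof. Theorems I and II are proved in §7.

**Convention.**

1. Coefficients are in $\mathbb F$ unless indicated otherwise. The nonzero scalars are $\pm1$.
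2. Categories of sheaves are stable $\infty$-categories. We write $\operatorname{Hom}$ for the complex of morphisms and $\operatorname{Hom}^*$ for its cohomology. Limits of complexes are homotopy limits.
3. A *ball* is a round open ball, and $\lambda B$ is its concentric dilate.

## §2. The action filtration and the spectral norm

Let $Z$ be a real vector space. Tamarkin's category $\mathcal T(T^*Z)$ consists of the sheaves on $Z\times\mathbb R_t$ which are left orthogonal to all sheaves microsupported in $\{\tau\le0\}$, where $\tau$ is dual to $t$. For $Z=0$ we obtain a category $\mathcal T$, which is symmetric monoidal under convolution $\otimes$ with unit $\mathbf 1=\mathbb F_{[0,\infty)}$.

Write $T_c$ for translation in $t$, and $\theta_c:F\to T_cF$ for the natural morphism when $c\ge0$. A *shift* of $F$ is an object $T_cF[m]$ with $(c,m)\in\mathbb R\times\mathbb Z$.

Let $ss(F)\subset T^*Z$ be the closure of the projection of $SS(F)\cap\{\tau=1\}$. For open $U$, let $\mathcal T(U)$ be the left orthogonal of the objects with $ss(F)\cap U=\emptyset$, and let $\iota_U$ be its inclusion. *Functors* between these categories are always $\mathcal T$-linear and colimit preserving. Tensor products of categories are taken over $\mathcal T$.

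**Definition 2.1.** For two objects or two functors $K,K'$, let $d(K,K')$ be the infimum of those $\delta$ for which there are morphisms $K\to T_\delta K'$ and $K'\to T_\delta K$ with both composites equal to $\theta_{2\delta}$. Put
$$\gamma(K,K')=2\inf_{c,m}d(K,T_cK'[m]). \tag{2.1}$$

As in (1.1), $\gamma$ is the least total level of a pair of mutually inverse classes. This reading of the spectral norm as an interleaving distance follows Kislev and Shelukhin [KiS]. Both $d$ and $\gamma$ satisfy the triangle inequality. Neither increases when we compose or tensor with a fixed functor.

We use the following known facts.

**(A1) Projectors** [KSZ]. The projector $P_U$ onto $\mathcal T(U)$, defined by the right adjoint of $\iota_U$, is a functor in the above sense. Objects of $\mathcal T(U)$ have $ss\subset\overline U$. There are natural identifications
$$\mathcal T(U)\otimes\mathcal T(V)=\mathcal T(U\times V),\qquad \operatorname{Fun}(\mathcal T(U),\mathcal T(V))=\mathcal T(U^a\times V),$$
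where $U^a$ is the image of $U$ under the fiberwise antipodal map. Moreover $P_{U\times V}=P_U\otimes P_V$. In particular, $\operatorname{Hom}(K,K')=0$ if $K$ and $K'$ take values in $\mathcal T(U)$ and $\mathcal T(V)$ with $U\cap V=\emptyset$.

**(A2) Hamiltonian isotopies** [GKS], [AI1], [AI2]. A compactly supported Hamiltonian $h$ determines an autoequivalence $K_h$, compatibly with composition. It moves microsupports by the contact lift of the time-one map, and it preserves compact supports and simple sheaves. For a universal constant $C_0$,
$$d(K_h,K_{h'})\le C_0\sup|h-h'|. \tag{2.2}$$
For a Hamiltonian diffeomorphism $\Psi$ we fix a generating Hamiltonian and write $K_\Psi$. The uniqueness statements of [GKS] give two further rules.

- We have $K_\Psi^{-1}K_hK_\Psi\cong K_{h\circ\Psi}$. This also holds when $\Psi$ acts on only one factor of a product.
- Suppose that $h$ agrees, on an invariant open set, with the momentum function of a linear flow on $Z$. Then $K_h$ agrees with push-forward by that flow on objects and kernels microsupported in this set.

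**(A3) The ball** [Ch], [Zh], [KSZ]. For a ball $B$ of radius $r$, put $a=\pi r^2$ and $E_c=\operatorname{Hom}^*(P_B,T_cP_B)$. Then
$$E_c=0\ \ (c<0),\qquad E_c=\mathbb F\theta_c\ne0\ \ (0\le c<a),\qquad \theta_c=0\ \ (c>a). \tag{2.3}$$

**(A4) Completeness** [AI2], [GV]. Every $d$-Cauchy sequence of objects, and hence of functors, has a limit. One such limit is a colimit of translates of a subsequence.

Any fully faithful functor $K$ on $\mathcal T(B)$ satisfies $\operatorname{Hom}^*(K,T_cK)=E_c$.

**Lemma 2.2.**

1. *$\operatorname{Hom}(F,F')=\lim_{c\downarrow0}\operatorname{Hom}(F,T_cF')$.*
2. *A $d$-limit of fully faithful functors is fully faithful.*
3. *Let $K,K':\mathcal T(B)\to\mathcal T(\mathbb R^{2n})$ be fully faithful with $\gamma(K,K')=0$. Then $K\cong T_cK'[m]$ for a unique $(c,m)$.*

*Proof.* (1) Checking stalks gives $\mathbf 1=\operatorname{colim}_{c\downarrow0}\mathbb F_{[-c,\infty)}$. Hence $F=\operatorname{colim}T_{-c}F$, which proves the claim.

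(2) Let $K_j\to K$, and consider the map
$$\operatorname{Hom}^*(F,T_cF')\to\operatorname{Hom}^*(KF,T_cKF').$$
Conjugating by a $\delta$-interleaving of $K$ with $K_j$ shows that its kernel and cokernel are killed by $\theta_{4\delta}$. Since $\delta$ is arbitrary, the map is an isomorphism of pro-systems as $c\downarrow0$. Now apply (1).

(3) Suppose $d(K',T_cK'[m])<\delta<a/2$. The interleaving morphisms are nonzero elements of $E^m_{\delta+c}$ and $E^{-m}_{\delta-c}$. By (2.3), $|c|\le\delta$ and $m=0$.

This proves uniqueness. It also shows that any sequence of shifts realizing $\gamma(K,K')=0$ converges. After a shift we may therefore assume $d(K,K')=0$.

The persistence module $M_c=\operatorname{Hom}^*(K,T_cK')$ is then arbitrarily closely interleaved with $E_c$. So for $0<c<c'<a$, the map $M_c\to M_{c'}$ has rank one, concentrated in degree zero. By (1), $M_0$ is spanned by one morphism $v:K\to K'$, and the image of $v$ spans each of these images. Define $w:K'\to K$ in the same way.

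After composition with $\theta$, the morphisms of a small interleaving are multiples of $v$ and $w$. Their composites remain nonzero below the level $a$. Hence $wv$ and $vw$ are nonzero elements of $E_0=\mathbb F$, and $v$ is an isomorphism. $\square$

## §3. Quantization of symplectic homeomorphisms

### 3.1. The local estimate

**Proposition 3.1.** *For each ball $B$ there are $C,\epsilon_0>0$ with the following property. If a compactly supported Hamiltonian diffeomorphism $\Psi$ moves every point of $10B$ by at most $\epsilon\le\epsilon_0$, then*
$$\gamma(K_\Psi\iota_B,\iota_B)\le C\epsilon .$$

*Proof.* Let $B$ have center $0$ and radius $r$. Put $A=K_\Psi\iota_B$ and $a=\pi r^2$.

*Step 1: a test object.* For $q\in\mathbb R^n$ with $|q|<2r$, set $b(q)=r^2(4-|q|^2/r^2)^{3/2}$. Let $W$ be the constant sheaf on
$$\{(q,t): |q|<2r,\ -b(q)\le t<b(q)\}.$$
It has compact support and is simple along a smooth Legendrian sphere. Since $|db|\le6r$, both $ss(W)$ and $ss(K_\Psi W)$ lie in $7B$ when $\epsilon<r/2$.

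*Step 2: exchanging the factors.* Let $h_0$ be the momentum function of the rotation of $\mathbb R^n\times\mathbb R^n$ which ends at $(q_1,q_2)\mapsto(-q_2,q_1)$. Let $h$ be $h_0$ multiplied by a radial cutoff function on $\mathbb R^{4n}$, equal to one up to radius $8r$ and supported within radius $9r$.

A degree argument gives $\Psi(10B)\supset9\overline B$. Therefore
$$\sup|h\circ(\mathrm{id}\times\Psi)-h|\le\operatorname{Lip}(h)\,\epsilon ,$$
however $\Psi$ behaves outside $10B$. By (A2),
$$d\big(K_h(1\otimes K_\Psi),\,(1\otimes K_\Psi)K_h\big)<\delta:=2C_0\operatorname{Lip}(h)\,\epsilon . \tag{3.1}$$
Choose $\epsilon_0<r/2$ so small that $10\delta<a$.

Precompose the two functors in (3.1) with $F\mapsto F\boxtimes W$, for $F\in\mathcal T(B)$. In both cases $K_h$ is applied within radius $8r$, where it acts by the rotation. We obtain a $\delta$-interleaving between the functors
$$F\mapsto (K_\Psi W)^-\boxtimes F\qquad\text{and}\qquad F\mapsto W^-\boxtimes K_\Psi F,$$
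where the superscript denotes reflection in $q$.

Restricting the first factor to a generic point near $0$ gives a $\delta$-interleaving between
$$V\otimes\iota_B\qquad\text{and}\qquad \mathbb F_{[-b,b)}\otimes A,\qquad\text{with } 2b>a. \tag{3.2}$$
Here $V$ is the restriction of $K_\Psi W$ to a line $\{q\}\times\mathbb R$. We take $q$ to be a regular value of the projection to $\mathbb R^n$ of the Legendrian of $K_\Psi W$. Then $V$ is constructible with compact support. It is therefore a finite direct sum of shifts of interval sheaves $\mathbb F_{[0,\ell)}$.

*Step 3: selecting one level.* If $K$ is $A$ or $\iota_B$, then (2.3) gives
$$\mathbb F_{[0,\ell)}\otimes K=\operatorname{fib}(\theta_\ell)\cong K\oplus T_\ell K[-1]\qquad\text{for }\ell>a. \tag{3.3}$$
By (3.2) and (3.3), after translating $V$, the morphism $\theta_{2\delta}(A)$ factors through $V\otimes\iota_B$.

For $c<a$ the space $E_c$ is spanned by $\theta_c$. So if $\theta_c(A)$ factors through a finite direct sum, it factors through one summand. Thus $\theta_{2\delta}(A)$ factors through $I\otimes\iota_B$, where $I$ is a shifted interval sheaf of some length $\ell$.

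Since $\theta_\ell(I)=0$, we have $\theta_{\ell+2\delta}(A)=0$, and hence $\ell+2\delta\ge a$. The morphism $\theta_{3\delta}(I)$ factors through an interval sheaf $I'$ of length $\ell+3\delta>a$. Therefore $\theta_{5\delta}(A)$ factors through $I'\otimes\iota_B$. By (3.3), it factors through a single shift $A'$ of $\iota_B$:
$$A\xrightarrow{\ v\ }A'\xrightarrow{\ w\ }T_{5\delta}A .$$

By (2.3), $vw=\lambda\theta_{5\delta}(A')$ for some $\lambda\in\mathbb F$. Then
$$0\neq\theta_{10\delta}(A)=wvwv=\lambda\theta_{10\delta}(A),$$
so $\lambda=1$. This proves $\gamma(A,\iota_B)\le5\delta$. $\square$

### 3.2. Passage to the limit

**Definition 3.2.** In the setting of Theorem III, a *quantization of $\psi$ over $B$* is a functor $K:\mathcal T(B)\to\mathcal T(\mathbb R^{2n})$ with $\gamma(K,K_{\Psi_j}\iota_B)\to0$.

*Proof of Theorem III.* For large $i$, a degree argument shows that $\Psi_i(11B)$ contains a fixed neighborhood of $\psi(10\overline B)$. By uniform continuity of $\psi^{-1}$, the maps $\Psi_i^{-1}\Psi_j$ tend to the identity uniformly on $10B$ as $i,j\to\infty$.

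Proposition 3.1 now shows that $K_{\Psi_j}\iota_B$ is $\gamma$-Cauchy. Interlacing two approximating sequences shows that Definition 3.2 does not depend on the sequence.

After passing to a subsequence and shifting its terms, we obtain a $d$-Cauchy sequence. Its limit exists by (A4) and is a quantization. Full faithfulness and uniqueness up to shift follow from Lemma 2.2. $\square$

We record two further properties. By (2.3),
$$\operatorname{Hom}(K,K)=\mathbb F . \tag{3.4}$$
Since $\mathcal T(U)$ is closed under shifts and colimits, (A4) gives
$$K(\mathcal T(B))\subset\mathcal T(U)\qquad\text{for every open }U\supset\psi(\overline B). \tag{3.5}$$

## §4. Gluing over a $C^0$-symplectic manifold

From now on $X$ is as in Theorem II. Fix a metric on $X$ and finitely many charts of its atlas. In each chart domain choose a compact set $X_\nu$, so that the interiors of the $X_\nu$ cover $X$.

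A symplectic embedding of a closed ball in $\mathbb R^{2n}$ extends to a compactly supported Hamiltonian diffeomorphism. By compactness there is therefore $r_0>0$ with the following property. On every ball of radius $r_0$ in the chart $\nu$ centered at a point of $X_\nu\cap X_\mu$, the transition map to the chart $\mu$ is a uniform limit of such diffeomorphisms.

Let $\mathcal P$ be the set of pairs consisting of an index $\nu$ and a ball in the chart $\nu$ which lies in $\operatorname{int}X_\nu$ and has diameter less than $\eta$ in $X$. We denote such a pair by $B$. Declare $B'<B$ if $\overline{B'}\subset B$ in $X$.

Choose $\eta$ small enough that, whenever $B'<B$, both $11B$ and the image of $11B'$ lie within distance $r_0/2$ of the center of $B$, measured in the chart of $B$.

We use the following consequence of [Lu, Theorem A.3.1].

**Lemma 4.1.** *Suppose a poset $\mathcal A$ maps monotonically to the contractible open subsets of a space $Y$. Assume that, for each $y\in Y$, the elements containing $y$ form a nonempty downward directed set. Then the homotopy colimit of these open sets maps by weak equivalences to $Y$ and to the nerve $|\mathcal A|$.*

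In particular $|\mathcal P|\simeq X$. For $B\in\mathcal P$, put $\mathcal D_B=\mathcal T(B)$, formed in the chart of $B$.

**Proposition 4.2.** *The assignment $B\mapsto\mathcal D_B$ extends to a homotopy coherent diagram of $\mathcal T$-linear categories on $\mathcal P$. For $B'<B$, its functor $\mathcal D_{B'}\to\mathcal D_B$ is a quantization of the transition map.*

*Proof.* Choose a quantization $K_{BB'}$ for each $B'<B$. It takes values in $\mathcal D_B$ by (3.5).

For $B''<B'<B$, the composite $K_{BB'}K_{B'B''}$ is again a quantization. To see this, approximate the transition map from the chart of $B'$ to that of $B$ on a ball of radius $r_0$. The composites of the approximations then converge on $11\overline{B''}$, and composition of functors is continuous for $\gamma$.

By uniqueness, $K_{BB'}K_{B'B''}$ is isomorphic to a unique shift of $K_{BB''}$. These shifts form a 2-cocycle on $|\mathcal P|$ with values in $\mathbb R\times\mathbb Z$. Since $H^2(X;\mathbb R\times\mathbb Z)=0$, we can shift the $K_{BB'}$ so that this cocycle vanishes.

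Now choose isomorphisms $K_{BB'}K_{B'B''}\cong K_{BB''}$. By (3.4), their failure to be associative is a 3-cocycle with values in $\mathbb F^\times$. Since $H^3(X;\mathbb F^\times)=0$, we can rescale them to be associative.

Finally, (3.4) shows that the spaces of quantizations have no homotopy groups above degree one. Hence no further coherence conditions arise. $\square$

Any tensor product of three of these functors is a $d$-limit of fully faithful functors, by (A1). By Lemma 2.2, it is fully faithful.

## §5. Twisted sectors in a Darboux chart

In this section we work in $\mathbb R^{6n}=(\mathbb R^{2n})^3$. Each $g\in S_3$ acts on $\mathcal T(\mathbb R^{6n})$ by permuting the factors. Let $|g|\in\{0,1,2\}$ be three minus the number of cycles of $g$. The subspace $\operatorname{Fix}g\subset\mathbb R^{6n}$ has codimension $2n|g|$.

For open $\Omega\subset\mathbb R^{6n}$, put
$$A_g(\Omega)=\operatorname{Hom}(\iota_\Omega,g\iota_\Omega).$$
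These complexes are contravariant in $\Omega$. They carry the associative product
$$A_g\otimes A_{g'}\to A_{gg'},\qquad x\cdot y=g(y)\circ x . \tag{5.1}$$

**Lemma 5.1.**

1. *If $\Omega$ is a product of three balls, then $A_1(\Omega)=\mathbb F\cdot\mathrm{id}$.*
2. *For a ball $B$, we have $A_g(B^3)\cong\mathbb F[-n|g|]$.*

*Proof.* For an endofunctor $K$ of $\mathcal T(T^*\mathbb R^N)$, restrict its kernel to the diagonal and push forward with compact supports. Call the result $\operatorname{Tr}K\in\mathcal T$. If $K$ takes values in $\mathcal T(U)$, adjunction gives
$$\begin{aligned}\operatorname{Hom}(K,T_cP_U)&=\operatorname{Hom}(K,T_c\,\mathrm{id})\\&=\operatorname{Hom}(\operatorname{Tr}K,T_c\mathbf 1)[-N]=(\operatorname{Tr}K)_c^\vee[-N].\end{aligned} \tag{5.2}$$
The last term involves the dual of the stalk at $c$. The last equality holds because the fiber of $\mathbb F_{[c,\infty)}\to\mathbb F_{\{c\}}$ is microsupported in $\{\tau\le0\}$.

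By (2.3) and (5.2), $\operatorname{Tr}P_B$ is supported in $[0,\infty)$ and has stalk $\mathbb F[-n]$ at $0$. For sheaves supported in $[0,\infty)$, the stalk at $0$ of a convolution is the tensor product of the stalks at $0$. As $\operatorname{Tr}$ is multiplicative, (5.2) proves (1).

For (2), base change shows that a cycle of length $l$ contributes the factor $\operatorname{Tr}(P_B^l)=\operatorname{Tr}P_B$. Therefore
$$\operatorname{Tr}(g^{-1}P_{B^3})=(\operatorname{Tr}P_B)^{\otimes(3-|g|)}.$$
Apply (5.2) to $A_g(B^3)=\operatorname{Hom}(g^{-1}P_{B^3},P_{B^3})$. $\square$

We next find generators. The kernel of $g$ is $\mathcal K_g=\mathbb F_{V_g\times[0,\infty)}$, where $V_g\subset Z=\mathbb R^{3n}\times\mathbb R^{3n}$ is the graph of the permutation. The space $\operatorname{Hom}^*(\mathbb F_{V_1},\mathbb F_{V_g})$ is one-dimensional. It is spanned by restriction followed by the Gysin map:
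$$m_g:\mathbb F_{V_1}\to\mathbb F_{V_1\cap V_g}\to\mathbb F_{V_g}[n|g|].$$
We use the same letter for the induced class in each $A_g(\Omega)$.

Let $s\neq s'$ be transpositions. Inside $V_s$, the subspaces $V_1\cap V_s$ and $V_s\cap V_{ss'}$ meet transversally, with intersection $V_1\cap V_{ss'}$. Gysin maps commute with transverse restriction, so
$$m_s\cdot m_{s'}=\pm m_{ss'}. \tag{5.3}$$

Fix a ball $B$. Let $\mathcal S$ be the poset of products $B_1\times B_2\times B_3$ of balls, where each $B_j$ equals $B$ or has closure in $B$. Order it factorwise as in §4. For $g\ne1$, let $\mathcal S^g$ consist of the products for which $\overline B_j\cap\overline B_{g(j)}=\emptyset$ for some $j$. Put
$$A_{g'}(\mathcal S,\mathcal S^g)=\operatorname{fib}\Big(\lim_{\mathcal S}A_{g'}\to\lim_{\mathcal S^g}A_{g'}\Big).$$
By Lemmas 4.1 and 5.1, the cohomology of $A_1(\mathcal S,\mathcal S^g)$ is $H^*(B^3,B^3\setminus\operatorname{Fix}g)$. By (A1), $A_g$ vanishes on $\mathcal S^g$. Hence $m_g$ lifts uniquely to a class of $A_g(\mathcal S,\mathcal S^g)$.

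**Lemma 5.2.** *The class $m_g$ generates $A_g(B^3)$. For $g\ne1$, the relative class*
$$m_g\cdot m_{g^{-1}}\in H^{2n|g|}(B^3,B^3\setminus\operatorname{Fix}g)$$
*is nonzero.*

*Proof.* Morphisms in $\mathcal T(U)$ map to sections of the sheaf $\mu hom$ over $U\times\mathbb R\subset\{\tau=1\}$. This map is compatible with restriction and composition, since it is the map from a presheaf of categories to its sheafification [KS, §6.1], [NS].

The kernel $\mathcal K_g$ is simple along the conormal bundle $\Lambda_g$ of $V_g$, placed at $t=0$. Identify $\Lambda_1$ with $\mathbb R^{6n}$, so that $\Lambda_1\cap\Lambda_g=\operatorname{Fix}g$. We claim that
$$\mu hom(\mathcal K_1,\mathcal K_1)=\mathbb F_{\Lambda_1},$$
that $\mu hom(\mathcal K_1,\mathcal K_g)$ and $\mu hom(\mathcal K_g,\mathcal K_1)$ are constant of rank one on $\operatorname{Fix}g$ up to degree, and that their generators compose to the Thom class of $\operatorname{Fix}g\subset\Lambda_1$, up to sign.

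Choose a linear symplectic map of $T^*Z$ taking $\Lambda_1$ to the zero section and $\Lambda_g$ to the conormal bundle of a subspace $N\subset Z$. On any given bounded region, this map is realized by a compactly supported Hamiltonian isotopy. Its quantization preserves $\mu hom$ and composition.

A simple microlocal sheaf on a contractible Legendrian is unique up to degree [KS, §§7.2, 7.5], [Gu]. We may therefore replace the two kernels by $\mathbb F_{Z\times[0,\infty)}$ and $\mathbb F_{N\times[0,\infty)}$. The three $\mu hom$ sheaves are then supported on the zero section, where they equal the ordinary internal Hom sheaves of $\mathbb F_Z$ and $\mathbb F_N$. The composite of the generators is
$$\mathbb F_Z\to\mathbb F_N\to\mathbb F_Z[\operatorname{codim}N].$$
With its support condition, this is the Thom class. The claim follows.

At $t=0$ and $\tau=1$, the sheaf $\mu hom(\mathcal K_1,\mathcal K_g)$ equals $\mu hom(\mathbb F_{V_1},\mathbb F_{V_g})$. The global sections of the latter are $\operatorname{Hom}(\mathbb F_{V_1},\mathbb F_{V_g})$ [KS, §4.4]. Thus $m_g$ is a nonzero section of a constant sheaf of rank one, and so it is nonzero on $B^3$. By Lemma 5.1, it generates $A_g(B^3)$.

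Likewise, $g(m_{g^{-1}})$ generates $\mu hom(\mathcal K_g,\mathcal K_1)$. The comparison with $\mu hom$ therefore takes $m_g\cdot m_{g^{-1}}$ to the Thom class in $H^*(B^3,B^3\setminus\operatorname{Fix}g)$, up to sign. $\square$

## §6. The global product

### 6.1. Definition of the algebra

Let $\mathcal Q$ be the set of tuples $\mathbf b=(B_1,B_2,B_3;B)$ of elements of $\mathcal P$ with all $B_j\le B$. Order it by
$$\mathbf b\le\mathbf b'\iff B_j'\le B_j\ \text{for all } j,\ \text{ and } B\le B'.$$
By Proposition 4.2, pre- and postcomposition define a diagram of categories on $\mathcal Q$. Set
$$\mathcal F=\lim_{\mathbf b\in\mathcal Q}\operatorname{Fun}\big(\mathcal D_{B_1}\otimes\mathcal D_{B_2}\otimes\mathcal D_{B_3},\ \mathcal D_B^{\otimes3}\big). \tag{6.1}$$
The tensor products $i_{\mathbf b}$ of the structure functors form an object $i\in\mathcal F$.

The group $S_3\times S_3$ acts on $\mathcal F$. Its first factor permutes the factors of the target; we write this action as $K\mapsto gK$. Its second factor permutes $B_1,B_2,B_3$ together with the factors of the source. Since $i$ comes from a third tensor power, it is canonically equivariant for the diagonal copy of $S_3$.

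Let $\operatorname{Hom}_G$ denote morphisms in the category of objects equivariant for the diagonal copy of $G$. The subgroup $G\times1$ commutes with this copy, so it acts on that category. Formula (5.1) thus defines associative algebras
$$\mathbb A=\bigoplus_{g\in S_3}\operatorname{Hom}^*(i,gi),\qquad \mathbb A_G=\bigoplus_{g\in G}\operatorname{Hom}^*_G(i,gi).$$
They have three formal properties.

- They are algebras over $H^*(|\mathcal Q|)$ and $H^*_G(|\mathcal Q|)$ respectively, because (6.1) is a limit of $\mathbb F$-linear categories.
- Forgetting equivariance is a homomorphism $\mathbb A_G\to\mathbb A$.
- A diagonal transposition normalizes both copies of $G$ and fixes $i$. It therefore induces a ring automorphism of $\mathbb A_G$ which exchanges the summands of $\sigma$ and $\sigma^{-1}$.

**Proposition 6.1.** *We have $H^*(|\mathcal Q|)=H^*(X)$ and $H^*_G(|\mathcal Q|)=H^*_G(X)$, and a transposition acts on the latter by $f\mapsto\bar f$. The summand of $g$ in $\mathbb A$, and in $\mathbb A_G$ when $g\in G$, is free of rank one over the corresponding ring. It has a generator $\alpha_g$ of degree $n|g|$, whose restriction to $(B,B,B;B)$ is $\pm m_g$.*

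*Proof.* We have
$$\operatorname{Hom}(i,gi)=\lim_{\mathcal Q}\operatorname{Hom}(i_{\mathbf b},gi_{\mathbf b}).$$
Let $\mathcal R\subset\mathcal Q$ consist of the tuples $(B',B',B';B)$. This is the twisted arrow poset of $\mathcal P$, so $|\mathcal R|\simeq|\mathcal P|\simeq X$. The group $S_3$ fixes it pointwise.

For $\mathbf b=(B_1,B_2,B_3;B)$, the elements of $\mathcal R$ below $\mathbf b$ form the twisted arrow poset of
$$\{B' : B_j\le B'\le B\text{ for all }j\}.$$
This set has the greatest element $B$, so its twisted arrow poset is contractible. By the cofinality theorem, limits over $\mathcal Q$ can be computed on $\mathcal R$. Applied to constant coefficients, this proves the first assertion.

For $\mathbf b=(B',B',B';B)$, the functor $i_{\mathbf b}$ is equivariant and fully faithful. Hence
$$\operatorname{Hom}(i_{\mathbf b},gi_{\mathbf b})=A_g(B'^3)=\mathbb F[-n|g|],$$
and enlarging $B$ induces an isomorphism.

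Shrinking $B'$ to $B''$ also induces an isomorphism. To see this, choose $B'''<B''$ in the same chart as $B'$. The quantization $\mathcal D_{B'''}\to\mathcal D_{B'}$ is a shift of the inclusion. By Lemma 5.2, the composite restriction from $B'$ to $B'''$ is nonzero. So the restriction from $B'$ to $B''$ is a nonzero map of one-dimensional spaces.

The diagram on $\mathcal R$ is thus a local system of rank one, placed in degree $n|g|$. It is trivial because $H^1(X;\mathbb F^\times)=0$. It is also trivial on $|\mathcal R|\times BG$, because $\operatorname{Hom}(G,\mathbb F^\times)=0$. This proves the remaining assertions. $\square$

We take $\alpha_1=1$, and choose the generators compatibly with $\mathbb A_G\to\mathbb A$.

### 6.2. Relation with the Euler classes

**Proposition 6.2.** *For distinct transpositions $s,s'$, we have*
$$\alpha_s\alpha_{s'}=\pm\alpha_{ss'},\qquad \alpha_s^2=\pm e(X)\qquad\text{in }\mathbb A. \tag{6.2}$$
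*Moreover,*
$$\alpha_\sigma\alpha_{\sigma^{-1}}=\pm e_G(X)\qquad\text{in }\mathbb A_G. \tag{6.3}$$

*Proof.* For degree reasons, $\alpha_s\alpha_{s'}$ is a scalar multiple of $\alpha_{ss'}$. The scalar is nonzero by (5.3) and Lemma 5.2.

We prove the other two identities together. Fix $g\ne1$. Let $\mathcal Q^g\subset\mathcal Q$ consist of the tuples for which $\overline B_j\cap\overline B_{g(j)}=\emptyset$ in $X$ for some $j$.

By (3.5) and (A1), $\operatorname{Hom}(i_{\mathbf b},gi_{\mathbf b})$ vanishes on $\mathcal Q^g$. Hence $\alpha_g$ lifts uniquely to a class relative to $\mathcal Q^g$. By full faithfulness and Lemma 5.1, $\operatorname{Hom}(i_{\mathbf b},i_{\mathbf b})=\mathbb F\cdot\mathrm{id}$ for every $\mathbf b\in\mathcal Q$. Therefore $\alpha_g\alpha_{g^{-1}}$ is the image of a class
$$\zeta\in H^{2n|g|}(|\mathcal Q|,|\mathcal Q^g|).$$
For $g=\sigma$, this construction is $G$-equivariant.

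The sets $B_1\times B_2\times B_3$ are contractible, so their homotopy colimit over $\mathcal Q^{\mathrm{op}}$ is equivalent to $|\mathcal Q|$. This homotopy colimit maps equivariantly to $X^3$, and its part over $\mathcal Q^g$ avoids $\operatorname{Fix}g$. Pulling back the Thom class of $\operatorname{Fix}g\subset X^3$ therefore gives a second class
$$U_g\in H^{2n|g|}(|\mathcal Q|,|\mathcal Q^g|),$$
which is again equivariant when $g=\sigma$.

Restricting to $\mathcal R$ and to the diagonals $B'\subset B'^3$ shows that the absolute class of $U_g$ is the restriction of this Thom class to $X\subset X^3$. This is $\pm e(X)$ if $g$ is a transposition, and $\pm e_G(X)$ if $g=\sigma$. It remains to prove $\zeta=\pm U_g$.

Project $\mathcal Q$ to $\mathcal P$ by the last entry. This exhibits $(|\mathcal Q|,|\mathcal Q^g|)$ as the homotopy colimit over $B\in\mathcal P$ of the pairs of fibers. By Lemma 4.1, the pair over $B$ is weakly equivalent to $(B^3,B^3\setminus\operatorname{Fix}g)$. Its cohomology is one-dimensional and is spanned by the restriction of $U_g$.

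By the Leray–Hirsch theorem, the relative cohomology of $(|\mathcal Q|,|\mathcal Q^g|)$ vanishes below degree $2n|g|$, and in that degree it is spanned by $U_g$. The same then holds equivariantly for $g=\sigma$. Thus $\zeta=\lambda U_g$ with $\lambda\in\mathbb F$.

To compute $\lambda$, forget equivariance and fix $B$. Restrict to the tuples $(B_1,B_2,B_3;B)$ whose entries all belong to the chart of $B$. They form the poset $\mathcal S$ of §5, with the opposite order. On it, the fully faithful functors $i_{\mathbf b}$ identify our diagram with the diagram of subcategories
$$\mathcal T(B_1\times B_2\times B_3)\subset\mathcal T(B^3).$$
Hence $\zeta$ restricts to the relative class $\pm m_g\cdot m_{g^{-1}}$. This is nonzero by Lemma 5.2, so $\lambda=\pm1$. $\square$

## §7. Proofs of the main theorems

*Proof of Theorem II.* Write $\alpha=\alpha_\sigma$ and $\beta=\alpha_{\sigma^{-1}}$ in $\mathbb A_G$. Both have degree $2n$. By Proposition 6.1, there is a unique $f\in H^{2n}_G(X)$ with
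$$\alpha^2=f\beta . \tag{7.1}$$

A transposition exchanges $\alpha$ and $\beta$ up to sign. Applying it to (7.1) gives $\beta^2=\pm\bar f\alpha$. By associativity and (6.3),
$$\pm f\bar f\,\alpha=f\beta^2=\alpha^2\beta=\alpha(\alpha\beta)=\pm e_G(X)\,\alpha .$$
Since $\alpha$ is a free generator, this proves (1).

For (2), label the three transpositions $s,s',s''$ so that $\sigma=ss'=s's''$. Then $ss''=\sigma^{-1}$. In $\mathbb A$, the relations (6.2) give
$$\alpha^2=\pm\alpha_s\alpha_{s'}\alpha_{s'}\alpha_{s''}=\pm e(X)\,\alpha_s\alpha_{s''}=\pm e(X)\,\beta .$$
Comparing this with the image of (7.1) in $\mathbb A$ proves (2). $\square$

*Proof of Theorem I.* Suppose that $X=S^{4k}$ has a $C^0$-symplectic structure. Theorem II applies with $n=2k$.

The classes $e(X)$ and $e_G(X)$ are topological, so we may compute them in the standard smooth structure. Let $x$ generate $H^{2n}(X)$. Then $e(X)=\pm2x$, which is nonzero modulo 3.

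The normal bundle of the diagonal in $X^3$ is $TX\otimes\mathbb C$, on which $G$ acts by cube roots of unity. This complex bundle is stably trivial. Hence $e_G(X)=\pm u^{2n}$.

Write $f=f_0u^n+f_1x$ with $f_0,f_1\in\mathbb F$. As $n$ is even, $\bar f=f$. Part (1) of Theorem II becomes
$$f_0^2u^{2n}+2f_0f_1\,xu^n=\pm u^{2n}.$$
Thus $f_0\ne0$ and $f_1=0$. But part (2) says $f_1x=\pm2x\neq0$. This contradiction proves the theorem. $\square$

## §8. Remarks on the remaining spheres

The last argument also excludes every product $S^{4k_1}\times\dots\times S^{4k_m}$. There again $\bar f=f$ and $f^2=\pm u^{2n}$. Since $2$ is invertible and $H^{>0}(X)$ is nilpotent, this forces $f=\pm u^n$. This contradicts Theorem II(2), because $\chi=2^m$ is not divisible by 3.

Our results do not decide the case of $S^{4k+2}$ with $k\ge1$. For odd $n$, the class $f=u^n+e(X)$ satisfies both conclusions of Theorem II. For $S^6$, which is almost complex, any obstruction would have to be of a different kind.

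A natural candidate is the real part of the 2-cocycle in the proof of Proposition 4.2. It defines a class in $H^2(X;\mathbb R)$ for every closed $C^0$-symplectic manifold $X$. We do not know whether its $n$-th power must be nonzero.
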